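\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\Lb}{\bar\Lambda}
\DeclareMathOperator{\B}{B}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\GL}{GL}
\let\le\leqslant
\let\ge\geqslant

\begin{document}

\title[Class number relations and units]{Class number relations and Galois modules of units for arbitrary finite groups}
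\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite group and $p$ a prime number. A relation between permutation representations of $G$ in characteristic $p$ forces a multiplicative relation between the $p$-parts of the class numbers of the intermediate fields in every Galois extension of number fields with group $G$. We prove that there are no other such class number relations, and for every Brauer relation in characteristic $0$ we find the exact set of $p$-adic valuations of its class number quotient. For odd $p$ we also determine, up to projective summands, which $\Z_p[G]$-lattices arise from the units of such extensions: the only constraint is the one that Herbrand's theorem places on the character. These results follow from a realisation theorem for $p$-class groups with an action of an arbitrary finite group.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
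This paper asks how much the Galois group of an extension of number fields dictates about its class groups and its units. We first set up the language in which the answer is stated.

Let $G$ be a finite group and $p$ a prime number. A \emph{$G$-extension} is a Galois extension $L/K$ of number fields together with an isomorphism $\Gal(L/K)\cong G$. The base field $K$ is allowed to vary. We write elements of the Burnside ring $\B(G)$ as sums $\Theta=\sum_H n_HH$ over conjugacy classes of subgroups. Such an element is a \emph{Brauer relation} over a field $F$ if $\sum_Hn_H[F[G/H]]$ vanishes in the Grothendieck group of finitely generated $F[G]$-modules with respect to direct sums. These relations form a group $\K_F(G)$. With $h$ denoting the class number, put
$$
h_L(\Theta)=\prod_H h(L^H)^{n_H}.
$$

Brauer \cite{Bra} and Kuroda \cite{Kur} expressed $h_L(\Theta)$ in terms of units when $\Theta\in\K_\Q(G)$. If $\Theta\in\K_{\F_p}(G)$, then $\ord_ph_L(\Theta)=0$ for all $L/K$; see Boltje \cite{Bol}. Applications of this kind motivated the classification of relations over $\Q$ by Bartel and Dokchitser \cite{BD}, and the work of Bartel and Spencer \cite{BS} in characteristic $p$. They raise the converse question: do relations in characteristic $p$ account for all class number relations at $p$, and what values can $h_L(\Theta)$ take otherwise? This has been studied by computation for small groups \cite{dSP,BdS}, and theoretically for dihedral groups \cite{Bar,CN}. Behind it lies the problem of which lattices arise from units. Herbrand's theorem says that $\Q\oplus(\Q\otimes\mathcal O_L^\times)$ is the permutation representation on the infinite places of $L$. The integral structure has mostly been investigated for special groups or special fields; see for example \cite{BLM} for cyclic $p$-groups and \cite{BL} for $p$-rational fields.

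The closest earlier existence result is the theorem of Ozaki \cite{Oza} that every finite $p$-group is the Galois group of the $p$-class field tower of some number field. It extends work of Yahagi \cite{Yah} on class groups, and was simplified and generalised by Hajir, Maire and Ramakrishna \cite{HMR}. It gives full control of $p$-class groups in unramified $G$-extensions when $G$ is a $p$-group. These constructions start from a field with finite $p$-class field tower. For general $G$ we know of no $G$-extension with that property, and we shall manage without one.

Write $A_L$ for the Sylow $p$-subgroup of the class group of $L$, and $U_L$ for the quotient of $\Z_p\otimes\mathcal O_L^\times$ by its torsion. A \emph{cover} of $G$ is a surjection of finite groups $\Gamma\to G$ whose kernel is an abelian $p$-group. Morphisms of covers are homomorphisms over $G$. The Galois group $\Gamma_L$ over $K$ of the Hilbert $p$-class field of $L$ is a cover, with kernel $A_L$. Finally, for $\Theta\in\B(G)$ write
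\begin{equation}\label{eq:mW}
\sum_Hn_H[\F_p[G/H]]=\sum_Wm_W[W],
\end{equation}
where $W$ runs over the indecomposable $\F_p[G]$-modules. Let $f_W$ be the degree over $\F_p$ of the residue field of the local ring $\End_G(W)$, and let $d_p(\Theta)\ge0$ be the greatest common divisor of the integers $m_Wf_W$. Thus $d_p(\Theta)=0$ if and only if $\Theta\in\K_{\F_p}(G)$.

\begin{theorem}\label{thm:main}
Let $G$ be a finite group, and let $p$ be a prime number.
\begin{enumerate}[leftmargin=*,label={\upshape(\Alph*)}]
\item There is a cover $\Gamma_0$ of $G$ such that every cover that surjects onto $\Gamma_0$ is isomorphic to $\Gamma_L$ for infinitely many unramified $G$-extensions $L/K$. In particular, there is a finite $\Z_p[G]$-module $A_0$ such that, for every finite $\Z_p[G]$-module $M$, some $G$-extension has $A_L\cong A_0\oplus M$.
\item Let $\Theta\in\B(G)$, and let $L/K$ range over all $G$-extensions.
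\begin{enumerate}[leftmargin=*,label={\upshape(\roman*)}]
\item The integer $\ord_ph_L(\Theta)$ is always zero if $\Theta\in\K_{\F_p}(G)$, and is unbounded otherwise.
\item If $\Theta\in\K_\Q(G)$, then the set of its values is exactly $d_p(\Theta)\Z$.
\end{enumerate}
\item Let $M$ be a $\Z_p[G]$-lattice.
\begin{enumerate}[leftmargin=*,label={\upshape(\roman*)}]
\item Suppose that $p$ is odd. There exist a $G$-extension $L/K$ and a projective $\Z_p[G]$-module $P$ with
$$U_L\cong M\oplus P$$
if and only if every element of $G$ of order divisible by $p$ has trace $-1$ on $M$. If $\Q_p\oplus(\Q_p\otimes M)$ is free over $\Q_p[G]$, then $P$ can be taken to be free.
\item For every $p$, including $p=2$, there is a $G$-extension $L/K$ such that $M$ is a direct summand of $U_L$.
\end{enumerate}
\end{enumerate}
All the extensions whose existence is asserted can be taken to be unramified.
\end{theorem}

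By part (B), two subgroups $H_1$, $H_2$ of $G$ satisfy $h(L^{H_1})=h(L^{H_2})$ in every $G$-extension if and only if $\F_p[G/H_1]\cong\F_p[G/H_2]$ for all $p$. So class numbers characterise the local integral equivalence studied by Sutherland \cite{Sut}.

For an example of (B)(ii), let $H_1$ and $H_2$ be the stabilisers in $\GL_3(\F_2)$ of a point and of a line in the Fano plane, and let $\Theta=H_1-H_2$. The non-incidence matrix has determinant $\pm32$, so $d_p(\Theta)=0$ for odd $p$. We have $\F_2[G/H_i]=\F_2\oplus W_i$, with $\End_G(W_i)=\F_2$ by double transitivity. Some Klein four-group fixes three points but only one line, so $W_1\not\cong W_2$ by Conlon's theorem (see \cite[\S2]{BS}). Hence $d_2(\Theta)=1$, and the ratios $h(L^{H_1})/h(L^{H_2})$ are precisely the numbers $2^n$ with $n\in\Z$.

Here is an outline of the proof. As in \cite{Oza,HMR}, we repeatedly replace $K$ by a cyclic extension of degree $p$, ramified at primes chosen with the Chebotarev density theorem, and we use free submodules of the units modulo $p$-th powers to control the effect on the class group. Section~\ref{sec:basic} collects the class field theory that this requires. The method needs $A_L$ to have few generators compared with $[K:\Q]$. The main new step, in Section~\ref{sec:reduction}, is to reach that situation unconditionally. We construct base changes of degree $p$ that multiply the number of generators by at most about $p-1$, however large the class group is. In Section~\ref{sec:prescribed} we then enlarge $\Gamma_L$ by one simple module at a time, which gives part (A). Section~\ref{sec:modules} constructs the modules and covers needed for parts (B) and (C), and ends with the proof of Theorem~\ref{thm:main}.

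Some questions remain open. We treat one prime at a time, and for $p=2$ we do not obtain a full classification of unit lattices. We also do not show that one may take $\Gamma_0=G$, which would require a $G$-extension with $p\nmid h(L)$.

\subsection*{Notation}
We fix $G$ and $p$, and put $\Lambda=\Z_p[G]$ and $\Lb=\F_p[G]$. The augmentation ideal of $\Lambda$ is $I$. Modules are left modules, and are finitely generated unless they are built from id\`eles. Dimensions are over $\F_p$, and $M_H$ denotes coinvariants. For an abelian group $B$ we write $B/p=B\otimes\F_p$. The least number of generators of a $\Lambda$-module $B$ is
\begin{equation}\label{eq:gen}
\gen(B)=\max_V\left\lceil\frac{\dim\Hom_G(B,V)}{\dim V}\right\rceil,
\end{equation}
where $V$ runs over the simple $\Lb$-modules.

We use the Krull--Schmidt theorem over $\Lambda$ and $\Lb$ freely. Recall that projective $\Lb$-modules are injective, and that a projective submodule of a $\Lambda$-lattice with torsion-free quotient is a direct summand. An element of $G$ is \emph{$p$-singular} if $p$ divides its order. A projective $\Lambda$-module is determined by its character, and the virtual $\Q_p[G]$-characters that vanish on $p$-singular elements are exactly the differences of characters of projective $\Lambda$-modules \cite[\S16.1--16.2]{Ser}.

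For a number field $F$ we put $E_F=\Z_p\otimes\mathcal O_F^\times$. We write $G_F$ for its absolute Galois group, $C_F$ for its id\`ele class group, and $\cU_F$ for the group of id\`eles that are units at all finite primes. We fix an isomorphism of abstract groups $\mu_p\cong\F_p$.

\section{Basic properties and duality theorems}\label{sec:basic}

\begin{definition}
A $G$-extension $L/K$ is \emph{standard} if it is unramified, $K$ is totally complex, and, in case $p$ is odd, $\mu_p\not\subset L$. We then put
$$
r(K)=[K:\Q]/2,\qquad\rho(L)=\gen(A_L),\qquad\tilde L=L(\mu_p),\qquad\tilde G=\Gal(\tilde L/K).
$$
\end{definition}

Standard extensions exist. Embed $G$ in an alternating group of degree at least $5$. Infinitely many quadratic fields have an extension with this alternating group that is unramified at all finite primes \cite{Uch,Yam}. Take one other than $\Q(\sqrt{-3})$, and adjoin $\sqrt{-l}$ for a large prime $l$. Since the group is perfect, the resulting top field $L$ contains no non-trivial root of unity of odd order, and $L/L^G$ is standard.

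For the rest of the section, let $L/K$ be standard. A finite prime $v\nmid p$ of $K$ is \emph{admissible} if it splits completely in $\tilde L$. Every admissible prime will come with a chosen prime $\tilde v$ of $\tilde L$ above it, and the Frobenius of $v$ in an abelian extension of $\tilde L$ means that of $\tilde v$. By the Chebotarev density theorem, every element of the Galois group of a finite abelian extension of $\tilde L$ is the Frobenius of infinitely many admissible primes. Whenever we choose primes, we take them to be distinct from each other and from those already in use.

Let $T$ be a finite set of admissible primes. Let $L_T$ be the maximal abelian $p$-extension of $L$ that is unramified outside $T$ and whose inertia groups are killed by $p$. It is Galois over $K$, and $\Gal(L_\emptyset/K)=\Gamma_L$. Put $A_T=\Gal(L_T/L)$ and $R_T=\bigoplus_wk_w^\times/p$, where $w$ runs over the primes of $L$ above $T$ and $k_w$ is the residue field. Class field theory gives an exact sequence of $\Lambda$-modules
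\begin{equation}\label{eq:ray}
E_L/p\to R_T\to A_T\to A_L\to0.
\end{equation}

For $F=K$ or $L$, let $\Sel(F)\subseteq F^\times/p$ consist of the classes of elements that generate the $p$-th power of a fractional ideal. It contains $E_F/p$. Dividing such an element by the $p$-th power of a suitable id\`ele gives the first map in an exact sequence
\begin{equation}\label{eq:sel}
\Sel(F)\to\cU_F/p\to C_F/p.
\end{equation}

If $w$ is the prime of $L$ below $\tilde v$, then the $p$-th power residue symbol at $\tilde v$ identifies $k_w^\times/p$ with $\F_p$. Let $e_v$ correspond to $1$. The $e_v$ for $v\in T$ form a $\Lb$-basis of $R_T$, and the natural map $\Sel(L)\to R_T$ has the form
$$
x\mapsto\sum_{v\in T}\lambda_v(x)e_v,\qquad\lambda_v\in\Hom_G(\Sel(L),\Lb).
$$
A $G$-homomorphism into $\Lb$ is determined by its coefficient at $1\in G$, which may be any linear form. For $\lambda_v$ this form is the Kummer character of the Frobenius of $v$ in $\tilde L(\Sel(L)^{1/p})$. Since $L^\times/p$ injects into $\tilde L^\times/p$, \emph{every element of $\Hom_G(\Sel(L),\Lb)$ equals $\lambda_v$ for infinitely many admissible $v$}. We regard this group of homomorphisms as a right $\Lb$-module.

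Part (a) of the next lemma is a case of the Gras--Munnier criterion \cite{GM}.

\begin{lemma}\label{lem:characters}
Let $S$ be a non-empty finite set of admissible primes.
\begin{enumerate}[leftmargin=*,label={\upshape(\alph*)}]
\item If $\sum_{v\in S}\lambda_v$ vanishes on $\Sel(L)^G$, then $K$ has a cyclic extension of degree $p$ that is ramified exactly at $S$.
\item Let $V$ be a $\Lb$-module, let $x\in V$, and let $a_v\in\Lb$ satisfy $\sum_{v\in S}\lambda_va_v=0$. Then there is a class in $H^1(K,V)$, unramified outside $S$, whose restriction to $L$ is a homomorphism $A_S\to V$ sending the image of $e_v$ to $a_vx$ for each $v\in S$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The sum of the residue symbols at the primes of $S$ is a character of $\cU_K/p$. Its value at $y\in\Sel(K)$ is the coefficient at $1$ of $\sum_v\lambda_v(y)=0$. By \eqref{eq:sel}, it comes from a character of $C_K/p$, which defines the required extension.

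(b) The $G$-homomorphism $\alpha\colon R_S\to\Lb$ with $\alpha(e_v)=a_v$ kills the image of $\Sel(L)$. By \eqref{eq:sel}, its coefficient at $1$ comes from some $\chi\in H^1(L,\F_p)$ that is unramified outside $S$. Shapiro's isomorphism $H^1(K,\Lb)\cong H^1(L,\F_p)$ is restriction followed by taking the coefficient at $1$. So the class corresponding to $\chi$ restricts to a $G$-homomorphism $A_S\to\Lb$ that induces $\alpha$ on $R_S$. Push this class forward along $\Lb\to V$, $a\mapsto ax$.
\end{proof}

\begin{definition}
A \emph{step} from $L/K$ is a $G$-extension $L'/K'$, where $K'/K$ is cyclic of degree $p$ and ramified exactly at a non-empty set of admissible primes, and $L'=LK'$.
\end{definition}

Here $K'$ is linearly disjoint from $\tilde L$ over $K$. Hence $L'/K'$ is again standard, with the same group $\tilde G$, and $r(K')=p\,r(K)$. We have $\Gal(L'/K)=G\times\langle\sigma\rangle$, where $\sigma$ generates $\Gal(L'/L)$.

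\begin{lemma}\label{lem:genus}
Let $L'/K'$ be a step, with $K'/K$ ramified exactly at $S$. Then $L_S$ is an unramified extension of $L'$, and the Artin map induces an isomorphism of $\Lambda$-modules $A_{L'}/(\sigma-1)A_{L'}\cong\Gal(L_S/L')$.
\end{lemma}
\begin{proof}
Clearly $L'\subseteq L_S$. The inertia groups of $L_S/L$ above $S$ are cyclic and killed by $p$, and they surject onto $\Gal(L'/L)$. So $L_S/L'$ is unramified. Conversely, an abelian $p$-extension of $L$ that contains $L'$ and is unramified over it lies in $L_S$. Thus $L_S$ is the largest subfield of the Hilbert $p$-class field of $L'$ that is abelian over $L$. That subfield is the fixed field of the commutator subgroup $(\sigma-1)A_{L'}$.
\end{proof}

For a $\Lb$-module $V$, put $V^D=\Hom(V,\mu_p)$. Let $H^1_T(V)\subseteq H^1(K,V)$ consist of the classes that are unramified outside $T$. Let $H^*_T(V)\subseteq H^1(K,V^D)$ consist of the classes that are trivial at $T$, and that annihilate the unramified subgroup of $H^1(K_v,V)$ at every other finite prime $v$. We write $\Sha^i$ for groups of everywhere locally trivial classes.

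\begin{theorem}[Global duality]\label{thm:duality}
Let $V$ be a $\Lb$-module, and $T$ a finite set of admissible primes.
\begin{enumerate}[leftmargin=*,label={\upshape(\alph*)}]
\item The difference $\dim H^1_T(V)-\dim H^*_T(V)$ equals
$$\dim H^0(K,V)-\dim H^0(K,V^D)+(\#T-r(K))\dim V.$$
\item Let $\Sigma$ be a finite set of finite primes disjoint from $T$. Suppose that $c_v\in H^1(K_v,V)$, for $v\in\Sigma$, satisfy $\sum_{v\in\Sigma}\inv_v(c_v\cup b)=0$ for all $b\in H^*_T(V)$. Then there is $c\in H^1(K,V)$, unramified outside $T\cup\Sigma$, such that $c-c_v$ is unramified at each $v\in\Sigma$.
\item For a finite extension $K_1/K$, restriction $\Sha^2(K,V)\to\Sha^2(K_1,V)$ is dual to corestriction $\Sha^1(K_1,V^D)\to\Sha^1(K,V^D)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (a) is the Greenberg--Wiles formula \cite[(8.7.9)]{NSW}. Each prime of $T$ contributes $\dim V$ to it, each complex place contributes $-\dim V$, and the other places contribute $0$. Part (b) follows from exactness at the middle term of the Poitou--Tate sequence \cite[(8.6.10)]{NSW}. Part (c) is the naturality of the duality \cite[(8.6.7)]{NSW}, applied to the map from $V$ to the module induced from its restriction to $G_{K_1}$.
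\end{proof}

Let $\cG$ be the Galois group of the maximal abelian extension of $\tilde L$ of exponent $p$ that is unramified outside $p$. It is a finite $\F_p[\tilde G]$-module, and it surjects onto $A_L/p$ because $p\nmid[\tilde L:L]$. The homomorphism $\lambda_v$ is an additive function of the Frobenius of $v$ in $\cG$. Classes in $H^*_\emptyset(V)$ are unramified outside $p$, so restriction to $\tilde L$ gives a map
\begin{equation}\label{eq:res}
H^*_\emptyset(V)\to\Hom_{\tilde G}(\cG,V^D),
\end{equation}
whose kernel lies in $H^1(\tilde G,V^D)$. A class lies in $H^*_T(V)$ exactly when its image kills the Frobenius elements of all $v\in T$.

We finish with a form of Tate's exact sequence for units \cite{Tat}. A cover $\Gamma$ with kernel $A$ has a class in $H^2(G,A)\cong\Ext^1_\Lambda(I,A)$, and so determines an extension of $\Lambda$-modules
$$0\to A\to Y(\Gamma)\to I\to0.$$

\begin{proposition}\label{prop:tate}
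Let $0\to\Omega\to\Lambda^b\to\Lambda^a\to Y(\Gamma_L)\to0$ be exact, and suppose that $r=r(K)\ge b$. Then there is an exact sequence
$$0\to\Lambda\to\Omega\oplus\Lambda^{r+a-b}\to E_L\to0.$$
If $p$ is odd, then $E_L=U_L$, and the sequence splits.
\end{proposition}
\begin{proof}
The fundamental class defines an extension $0\to C_L\to\mathcal V\to I_\Z\to0$, where $I_\Z$ is the augmentation ideal of $\Z[G]$ and $\mathcal V$ is cohomologically trivial \cite[Ch.~III, \S1]{NSW}. Since $L/K$ is unramified, $\cU_L$ is also cohomologically trivial. By the Shafarevich--Weil theorem \cite[Ch.~XV]{AT}, the fundamental class maps to the class of $\Gamma_L$ in $H^2(G,A_L)$. We obtain an exact sequence
$$0\to E_L\to\Z_p\otimes\cU_L\to\Z_p\otimes\mathcal V\to Y(\Gamma_L)\to0$$
with cohomologically trivial middle terms. Lifting the identity of $Y(\Gamma_L)$ to a map from the given sequence to this one, we get a map $\Omega\to E_L$ that is an isomorphism on the Tate cohomology of every subgroup of $G$.

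Extend it to a surjection $\Omega\oplus\Lambda^n\to E_L$ with non-zero kernel $Q$. The lattice $Q$ is cohomologically trivial, hence projective. If $\chi$ is the regular character, then $\Omega$ has character $(b-a+1)\chi-1$, and $E_L$ has character $r\chi-1$ by Herbrand's theorem. So $Q$ is free of rank $m=n+b-a+1-r$.

The kernel of $Q/p\to(\Omega\oplus\Lambda^n)/p$ is isomorphic to $E_L[p]$, which is $0$ for odd $p$, and is the trivial module $\F_2$ for $p=2$. A $G$-fixed vector of $\Lb^m$ can be moved into the first summand by $\GL_m(\Z_p)$. We can therefore write $Q=\Lambda\oplus\Lambda^{m-1}$ in such a way that the second summand injects into $\Omega\oplus\Lambda^n$ modulo $p$. It is then a direct summand, and the quotient by it is isomorphic to $\Omega\oplus\Lambda^{n-m+1}$. This gives the sequence. For odd $p$, the module $E_L$ is torsion-free, so the sequence splits.
\end{proof}

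\section{Main reduction to class groups with few generators}\label{sec:reduction}
The main result of this section is Theorem~\ref{thm:ample}, which provides the starting point for the rest of the construction. The idea is to ramify a set of primes that generates the class group. The norm element of $\Gal(L'/L)$ then kills $A_{L'}/p$, which removes one of the $p$ layers of this module.

\begin{proposition}\label{prop:growth}
There is a constant $c$, depending only on $G$ and $p$, such that every standard $G$-extension $L/K$ admits a step $L'/K'$ with
$$\rho(L')\le(p-1)(\rho(L)+c).$$
\end{proposition}
\begin{proof}
Put $\rho=\rho(L)$. We write $O(1)$ for quantities bounded in terms of $G$ and $p$.

First, we choose the primes. For each simple $\F_p[\tilde G]$-module $W$, the group $\Hom_{\tilde G}(\cG,W)$ is a vector space over the finite field $\End_{\tilde G}(W)$. Consider two subspaces of it. The first is $\Hom_{\tilde G}(A_L/p,W)$. The second is the image of \eqref{eq:res} if $W=V^D$ for a simple $\Lb$-module $V$, and is zero otherwise. Choose a linear map
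$$\epsilon_W\colon\Hom_{\tilde G}(\cG,W)\to W^\rho$$
whose restriction to each of the two subspaces is injective or surjective. To do so, choose a map of maximal rank on their intersection, extend it with maximal rank to each of them, and extend arbitrarily from their sum. The first subspace has dimension at most $\rho\dim W$, so $\epsilon_W$ is injective on it.

Evaluation identifies the largest semisimple quotient of $\cG$ with
$$\bigoplus_W\Hom_{\End_{\tilde G}(W)}\bigl(\Hom_{\tilde G}(\cG,W),W\bigr).$$
Hence there are $\gamma_1,\dots,\gamma_\rho\in\cG$ such that $\epsilon_W(f)=(f(\gamma_1),\dots,f(\gamma_\rho))$ for all $W$ and $f$. Let $T$ be a set of $\rho$ admissible primes with these Frobenius elements. No non-zero homomorphism from $A_L/p$ to a simple module kills all the $\gamma_i$, so the primes of $L$ above $T$ generate $A_L$.

Next, we bound $\gen(A_T)$. Let $V$ be a simple $\Lb$-module. By the choice of $\epsilon_{V^D}$ and the remarks on \eqref{eq:res},
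$$\dim H^*_T(V)\le\max\{\dim H^*_\emptyset(V)-\rho\dim V,\,0\}+O(1).$$
Applying Theorem~\ref{thm:duality}(a) to $T$ and to $\emptyset$, we deduce that
\begin{equation}\label{eq:bound}
\dim H^1_T(V)\le\max\{\dim H^1_\emptyset(V),\,\rho\dim V\}+O(1).
\end{equation}
Since $L/K$ is unramified, $H^1_T(V)=H^1(\Gal(L_T/K),V)$. The inflation--restriction sequence therefore gives $\dim H^1_T(V)=\dim\Hom_G(A_T,V)+O(1)$. In the same way,
$$\dim H^1_\emptyset(V)=\dim\Hom_G(A_L,V)+O(1)\le\rho\dim V+O(1).$$
By \eqref{eq:bound} and \eqref{eq:gen}, we conclude that $\gen(A_T)\le\rho+O(1)$.

Finally, we construct the step. Let $v_0$ be an admissible prime with Frobenius $-\sum_i\gamma_i$, and put $S=T\cup\{v_0\}$. Then $\sum_{v\in S}\lambda_v=0$, so Lemma~\ref{lem:characters}(a) gives a step $L'/K'$ with $K'/K$ ramified exactly at $S$. The kernel of $A_S\to A_T$ is generated by the image of $e_{v_0}$, so $\gen(A_S)\le\rho+O(1)$. By Lemma~\ref{lem:genus}, there is an exact sequence
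$$0\to A_{L'}/(\sigma-1)A_{L'}\to A_S\to\F_p\to0.$$
As $\dim\Ext^1_\Lambda(\F_p,V)=O(1)$ for simple $V$, formula \eqref{eq:gen} shows that the first term is generated by $\rho+O(1)$ elements. Lifts $a_j$ of these generate $A_{L'}$ over $\Lambda[\sigma]$, because $\sigma-1$ acts nilpotently.

The element $1+\sigma+\dots+\sigma^{p-1}$ maps $A_{L'}$ into the image of $A_L$. That image lies in $pA_{L'}$, since $A_L$ is generated by primes that become $p$-th powers in $L'$. Hence $(\sigma-1)^{p-1}$ kills $A_{L'}/p$. So the elements $(\sigma-1)^ia_j$ with $0\le i\le p-2$ generate $A_{L'}/p$, and therefore $A_{L'}$, over $\Lambda$.
\end{proof}

\begin{definition}
A $G$-extension $L/K$ is \emph{ample} if it is standard and $r(K)\ge6(\#G)^2(\rho(L)+1)$.
\end{definition}

\begin{theorem}\label{thm:ample}
There exists an ample $G$-extension.
\end{theorem}
\begin{proof}
Start from a standard extension $L_0/K_0$, and apply Proposition~\ref{prop:growth} repeatedly to obtain extensions $L_n/K_n$. Then $r(K_n)\ge p^n$. The numbers $x_n=\rho(L_n)/p^n$ satisfy $x_{n+1}\le(1-1/p)(x_n+c/p^n)$, so they tend to $0$. Hence $L_n/K_n$ is ample for large $n$.
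\end{proof}

Ampleness will be used through its effect on the units.

\begin{lemma}\label{lem:free}
Let $D$ be a submodule of a free $\Lb$-module $\Phi$ of rank $n$, and let $m\le n$.
\begin{enumerate}[leftmargin=*,label={\upshape(\alph*)}]
\item If $\dim D\le m$, then $\Phi$ has a free submodule of rank $n-m$ that meets $D$ trivially.
\item If $\dim\Phi/D\le m$, then $D$ contains a free module of rank $n-m$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The module $D$ embeds in $\Lb^m$, so an injective hull of $D$ inside $\Phi$ is isomorphic to a summand of $\Lb^m$. A complement to it has a free summand of rank $n-m$.

(b) We can write $\Phi=P\oplus P'$, where $P$ is a projective cover of $\Phi/D$ and $P'\subseteq D$. Again $P$ is isomorphic to a summand of $\Lb^m$.
\end{proof}

\begin{lemma}\label{lem:minkowski}
If $L/K$ is ample, then $E_L/p$ contains a free $\Lb$-module of rank $4\,\#G\,(\rho(L)+1)$.
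\end{lemma}
\begin{proof}
In Proposition~\ref{prop:tate} we may take $a=\rho(L)+\#G$ and $b=a\,\#G$, so that $b\le(\#G)^2(\rho(L)+1)$. Then $E_L/p$ is the quotient of $\Omega/p\oplus\Lb^{r+a-b}$ by a submodule of dimension at most $\#G$. By Lemma~\ref{lem:free}(a), it contains a free module of rank $r-b-\#G\ge4(\#G)^2(\rho(L)+1)$.
\end{proof}

\section{Prescribed class groups}\label{sec:prescribed}
In this section we prove Theorem~\ref{thm:realise}, which realises all covers lying over that of an ample extension. Proposition~\ref{prop:absorb} turns a ray class group into the class group of a larger field, and Proposition~\ref{prop:ray} supplies the ray class groups that we need.

\begin{proposition}\label{prop:absorb}
Let $L/K$ be ample, and let $T$ consist of at most one admissible prime. Then there is a step $L'/K'$ such that the Hilbert $p$-class field of $L'$ is $L_TK'$, and restriction is an isomorphism of covers $\Gamma_{L'}\cong\Gal(L_T/K)$.
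\end{proposition}
\begin{proof}
Put $s=\rho(L)+1$. By \eqref{eq:ray}, the module $A_T$ has generators $a_1,\dots,a_s$. By Lemma~\ref{lem:minkowski}, $E_L/p$ contains a free module of rank $4s\,\#G$. Its elements that become $p$-th powers in $\tilde LL_T$ form a submodule, which by Kummer theory has dimension at most $\dim A_T/p\le s\,\#G$. For $v\in T$, the kernel of $\lambda_v$ has codimension at most $\#G$. Since $3s\,\#G-\#G\ge s+\#G$, Lemma~\ref{lem:free} gives a free submodule $\Phi\subseteq E_L/p$, with a basis consisting of $\varepsilon_1,\dots,\varepsilon_s$ and $\eta_g$ for $g\in G$, such that
$$\tilde L(\Phi^{1/p})\cap\tilde LL_T=\tilde L,\qquad\lambda_v(\Phi)=0\quad\text{for }v\in T.$$

We have $\Gal(\tilde LL_T/\tilde L)=A_T$. So we can choose admissible primes $v_1,\dots,v_s$ such that $v_i$ has Frobenius $a_i$ in $A_T$, and such that $\lambda_{v_i}(\varepsilon_j)=\delta_{ij}$ and $\lambda_{v_i}(\eta_g)=0$. Since $\Lb$ is injective, there are $\theta_g\in\Hom_G(\Sel(L),\Lb)$ with $\theta_g(\eta_h)=\delta_{gh}$ and $\theta_g(\varepsilon_j)=0$. Choose an admissible prime $v_0$ with
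$$\lambda_{v_0}=-\sum_{v\in T}\lambda_v-\sum_{i=1}^s\lambda_{v_i}+\sum_{g\in G}\theta_g\cdot(g-1),$$
and put $S=\{v_0,\dots,v_s\}$. Each $\theta_g$ maps $\Sel(L)^G$ into the multiples of $\sum_{h\in G}h$, which are killed by $g-1$. Hence Lemma~\ref{lem:characters}(a) gives a step $L'/K'$ with $K'/K$ ramified exactly at $T\cup S$.

We claim that $L_{T\cup S}=L_TL'$. The group $\Gal(L_{T\cup S}/L_T)$ is the image of $R_S$ in $A_{T\cup S}$. Under $E_L/p\to R_{T\cup S}$ we have
$$\varepsilon_j\mapsto e_{v_j}-e_{v_0},\qquad\eta_g\mapsto(g-1)e_{v_0}.$$
These elements generate a submodule of index $p$ in $R_S$. So $[L_{T\cup S}:L_T]\le p$ by \eqref{eq:ray}. The field $L'$ lies in $L_{T\cup S}$, but not in $L_T$, because $L'/L$ is ramified above $S$. This proves the claim.

Lemma~\ref{lem:genus} now gives
$$A_{L'}/(\sigma-1)A_{L'}\cong\Gal(L_TL'/L')\cong A_T.$$
A prime of $L'$ above $S$ has residue degree $1$ over $L$, so its class maps to the Frobenius of the prime of $L$ below it. By the choice of the $v_i$, the classes of these primes generate $A_{L'}/(\sigma-1)A_{L'}$, and hence generate $A_{L'}$ over $\Z_p[\sigma]$. They are fixed by $\sigma$, because the primes are totally ramified over $L$. Therefore $(\sigma-1)A_{L'}=0$, and the Hilbert $p$-class field of $L'$ is $L_TK'$. The last assertion follows because $K'\cap L_T=K$.
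\end{proof}

We call a step given by Proposition~\ref{prop:absorb} with $T=\emptyset$ \emph{neutral}. A neutral step preserves $\Gamma_L$ and multiplies $r(K)$ by $p$, so it preserves ampleness.

\begin{lemma}\label{lem:lift}
Let $L/K$ be ample, and let $\Gamma\to\Gamma_L$ be a surjection of covers whose kernel $V$ is a simple $\Lb$-module. After two neutral steps, the map $G_K\to\Gamma_L$ lifts to a continuous homomorphism $G_K\to\Gamma$ that is ramified only at admissible primes.
\end{lemma}
\begin{proof}
Let $K\subset K_1\subset K_2$ be the base fields of two successive neutral steps. The groups $\Gamma_L$ and $\tilde G$ are the same over all three fields.

The map $G_K\to\Gamma_L$ is unramified, so at every place it has an unramified local lift to $\Gamma$. The obstruction to a global lift therefore lies in $\Sha^2(K,V)$. By the Chebotarev density theorem, $\Sha^1(K_1,V^D)\subseteq H^1(\tilde G,V^D)$. So every element of $\Sha^1(K_1,V^D)$ is the restriction of some $b\in H^1(K,V^D)$, and has corestriction $pb=0$. By Theorem~\ref{thm:duality}(c), the obstruction vanishes over $K_1$, and there is a lift $\psi\colon G_{K_1}\to\Gamma$.

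For each prime $v$ of $K_1$ at which $\psi$ ramifies, let $c_v\in H^1(K_{1,v},V)$ be the class by which $\psi$ differs from an unramified local lift. Let $\Sigma$ be the set of primes $w$ of $K_2$ above these $v$, and let $c_w$ be the restriction of $c_v$. For $b\in H^1(\tilde G,V^D)$ we have
$$\sum_{w\in\Sigma}\inv_w(c_w\cup b)=p\sum_v\inv_v(c_v\cup b)=0.$$
Now work over $K_2$. Choose a finite set $T$ of admissible primes, disjoint from $\Sigma$, whose Frobenius elements generate $\cG$. Then $H^*_T(V)\subseteq H^1(\tilde G,V^D)$ by the remarks on \eqref{eq:res}. Theorem~\ref{thm:duality}(b) gives $c\in H^1(K_2,V)$, unramified outside $T\cup\Sigma$, such that $c-c_w$ is unramified for $w\in\Sigma$. Multiplying $\psi|_{G_{K_2}}$ by a cocycle representing $-c$ gives a lift that is unramified outside $T$.
\end{proof}

\begin{proposition}\label{prop:ray}
In the situation of Lemma~\ref{lem:lift}, after two neutral steps there is an admissible prime $u$ such that $\Gal(L_{\{u\}}/K)\cong\Gamma$ as covers.
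\end{proposition}
\begin{proof}
Make the two steps, and let $\psi_0\colon G_K\to\Gamma$ be a lift that is unramified outside a finite set $T$ of admissible primes. It maps inertia groups into $V$, so its restriction to $G_L$ is a $G$-equivariant homomorphism that factors through $A_T$. Fix a non-zero $x\in V$, and let $J\subset\Lb$ be its annihilator, so that $V\cong\Lb/J$. For $v\in T$ write $\psi_0(e_v)=a_vx$ with $a_v\in\Lb$, and put
$$\lambda=\sum_{v\in T}\lambda_va_v.$$
Since $E_L/p$ maps to zero in $A_T$, we have $\lambda(E_L/p)\subseteq J$.

Let $y_1,\dots,y_n$ generate the left ideal $J$, with $n=\#G$. By Lemma~\ref{lem:minkowski}, there is a free submodule of $E_L/p$ with basis $\varepsilon_1,\dots,\varepsilon_n$. Put $b_j=y_j-\lambda(\varepsilon_j)\in J$. Choose admissible primes $u_1,\dots,u_n$ with $\lambda_{u_i}(\varepsilon_j)=\delta_{ij}$, and then an admissible prime $u$ with
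$$\lambda_u=\lambda+\sum_{j=1}^n\lambda_{u_j}b_j.$$
Apply Lemma~\ref{lem:characters}(b) to this relation. It gives a class in $H^1(K,V)$, unramified outside $T\cup\{u,u_1,\dots,u_n\}$, whose restriction to $L$ satisfies
$$e_u\mapsto x,\qquad e_v\mapsto-a_vx\quad(v\in T),\qquad e_{u_j}\mapsto-b_jx=0.$$
Multiplying $\psi_0$ by a cocycle in this class gives a lift $\psi$ that is ramified only at $u$, with $\psi(e_u)=x$. Its image contains $V$, so $\psi$ induces a surjection of covers $\Gal(L_{\{u\}}/K)\to\Gamma$.

On the other hand, $\lambda_u(\varepsilon_j)=y_j$, so the cokernel of $E_L/p\to R_{\{u\}}$ is a quotient of $\Lb/J$. By \eqref{eq:ray}, we have $[L_{\{u\}}:K]\le\#V\cdot\#\Gamma_L=\#\Gamma$. Hence the surjection is an isomorphism.
\end{proof}

\begin{theorem}\label{thm:realise}
Let $L/K$ be ample, and let $\Gamma\to\Gamma_L$ be a surjection of covers. Then there are ample $G$-extensions $L'/K'$, with $r(K')$ arbitrarily large, such that $\Gamma_{L'}\cong\Gamma$.
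\end{theorem}
\begin{proof}
Let $A$ be the kernel of $\Gamma\to G$. By neutral steps we can make $r(K)$ as large as we wish, and in particular at least $6(\#G)^2(\gen(A)+1)$. Any extension obtained by further steps is then ample, provided that its $p$-class group is a quotient of $A$.

A composition series of the $\Lambda$-module $\ker(\Gamma\to\Gamma_L)$ gives surjections of covers
$$\Gamma=\Gamma^{(m)}\to\Gamma^{(m-1)}\to\dots\to\Gamma^{(0)}=\Gamma_L$$
with simple kernels. If we have reached an extension with cover $\Gamma^{(i)}$, where $i<m$, then Proposition~\ref{prop:ray}, followed by Proposition~\ref{prop:absorb} with $T=\{u\}$, produces one with cover $\Gamma^{(i+1)}$. The theorem follows by induction.
\end{proof}

\section{Explicit modules}\label{sec:modules}
It remains to choose the covers to which Theorem~\ref{thm:realise} is applied. Lemmas~\ref{lem:divisible} and~\ref{lem:values} deal with class numbers, and Lemma~\ref{lem:syzygy} with units.

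Recall that every summand $W$ of a permutation $\Lb$-module is the reduction of a summand $\hat W$ of a permutation $\Lambda$-lattice, unique up to isomorphism, and that $\End_G(\hat W)/p=\End_G(W)$ \cite[\S3.11]{Ben}. The first lemma is a slight refinement of the known class number relations.

\begin{lemma}\label{lem:divisible}
For every $\Theta\in\B(G)$ and every $G$-extension $L/K$, we have $\ord_ph_L(\Theta)\in d_p(\Theta)\Z$.
\end{lemma}
\begin{proof}
The groups $A_{L^H}$ form a cohomological Mackey functor \cite{Bol}. By Yoshida's theorem \cite{Yos}, they are therefore the values at the lattices $\Z_p[G/H]$ of an additive functor $\mathcal A$ from permutation $\Lambda$-lattices to finite abelian $p$-groups. This functor extends to direct summands. In the notation of \eqref{eq:mW},
$$\ord_ph_L(\Theta)=\sum_Wm_W\ord_p\#\mathcal A(\hat W),$$
where the sum is over those $W$ with $m_W\neq0$. Each $\mathcal A(\hat W)$ is a finite module over the local ring $\End_G(\hat W)$, whose residue field has order $p^{f_W}$. So $f_W$ divides $\ord_p\#\mathcal A(\hat W)$.
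\end{proof}

The first half of the next proof is Auslander's argument that dimensions of homomorphism spaces determine a module. The second half uses a construction of Bongartz \cite{Bon}.

\begin{lemma}\label{lem:values}
Let $\Theta=\sum_Hn_HH\in\B(G)$, and for a $\Lb$-module $M$ put $\varphi(M)=\sum_Hn_H\dim M_H$. Then the values of $\varphi$ generate the group $d_p(\Theta)\Z$. If $\Theta\in\K_\Q(G)$, then every element of this group is a value.
\end{lemma}
\begin{proof}
Write $\langle M,N\rangle=\dim\Hom_G(M,N)$. Since $\dim M_H=\langle M,\F_p[G/H]\rangle$, we have $\varphi(M)=\sum_Wm_W\langle M,W\rangle$. This lies in $d_p(\Theta)\Z$, because $\Hom_G(M,W)$ is an $\End_G(W)$-module.

For each indecomposable $W$ there is a left almost split map $W\to W'$ \cite[Ch.~V]{ARS}. This means that a map from $W$ factors through $W'$ if and only if it is not a split monomorphism. Let $W''$ be its cokernel. For indecomposable $N$, the integer
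$$\langle W,N\rangle-\langle W',N\rangle+\langle W'',N\rangle$$
is the dimension of the cokernel of $\Hom_G(W',N)\to\Hom_G(W,N)$. It is $f_W$ if $N\cong W$, and $0$ otherwise. Hence $\varphi(W)-\varphi(W')+\varphi(W'')=m_Wf_W$, which proves the first assertion.

Now let $\Theta\in\K_\Q(G)$. We may assume that $d_p(\Theta)\ne0$. The values of $\varphi$ form a submonoid of $\Z$, so it suffices to show that both signs occur. Write \eqref{eq:mW} as $[M_+]-[M_-]$, where $M_+$ and $M_-$ have no indecomposable summand in common. They have equal dimension, so both are non-zero. If $M$ is a summand of a permutation module, then $\hat M_H$ is torsion-free, so $\dim M_H$ is the inner product of the characters of $\hat M$ and $\Q_p[G/H]$. Since $\Theta\in\K_\Q(G)$, it follows that $\varphi(M_+)=\varphi(M_-)=0$.

Let $M_+\to M_-^n$ be a map whose components span $\Hom_G(M_+,M_-)$, and let $M$ be its cokernel. Every map $M_+\to M_-$ factors through this map. The identity of $M_+$ does not, because $M_+$ is not a summand of $M_-^n$. Therefore
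\begin{align*}
\langle M,M_-\rangle&=n\langle M_-,M_-\rangle-\langle M_+,M_-\rangle,\\
\langle M,M_+\rangle&>n\langle M_-,M_+\rangle-\langle M_+,M_+\rangle.
\end{align*}
Subtracting gives $\varphi(M)>n\varphi(M_-)-\varphi(M_+)=0$. The same argument for $-\Theta$ gives a negative value.
\end{proof}

The last lemma is close to the methods of Gruenberg and Weiss in their study of transfer kernels \cite{GW}.

\begin{lemma}\label{lem:syzygy}
Let $\Gamma_0$ be a cover, and let $M$ be a $\Lambda$-lattice on which every $p$-singular element has trace $-1$. Then there are a cover $\Gamma$ surjecting onto $\Gamma_0$, a projective $\Lambda$-module $P$, and an exact sequence
$$0\to M\oplus P\to\Lambda^b\to\Lambda^a\to Y(\Gamma)\to0.$$
\end{lemma}
\begin{proof}
Dualising a free presentation of $\Hom(M,\Z_p)$ gives an exact sequence of lattices $0\to M\to F_1\to F_0\to N\to0$, with $F_0$ and $F_1$ free. Every $p$-singular element has trace $-1$ on $N$, and also on $\Q_p\otimes Y(\Gamma_0)=\Q_p\otimes I$.

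Choose a surjection $N\oplus\Lambda^k\to Y(\Gamma_0)$, with kernel $Z$. The character of $Z$ vanishes on $p$-singular elements, so it is the character of a projective module minus that of a free module. After increasing $k$, with the new summands mapping to zero, we may assume that it is the character of a projective module $Q$. We can then embed $Q$ in $Z$ with finite index. Put $Y=(N\oplus\Lambda^k)/Q$.

The map $Y\to Y(\Gamma_0)$ is surjective with finite kernel. So $Y$ is an extension of $I$ by a finite module $A$ that surjects onto the kernel of $\Gamma_0\to G$, and its class in $\Ext^1_\Lambda(I,A)$ pushes forward to the class of $Y(\Gamma_0)$. Hence $Y=Y(\Gamma)$ for a cover $\Gamma$ that surjects onto $\Gamma_0$.

The kernel of $F_0\oplus\Lambda^k\to Y$ is an extension of $Q$ by $F_1/M$, so it is isomorphic to $(F_1/M)\oplus Q$. Choose $P$ such that $Q\oplus P$ is free. Then $F_1\oplus Q\oplus P$ surjects onto this module with kernel $M\oplus P$, as required.
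\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:ample}, there is an ample $G$-extension $L_0/K_0$. Put $\Gamma_0=\Gamma_{L_0}$ and $A_0=A_{L_0}$. The first assertion of part (A) follows from Theorem~\ref{thm:realise}. For the second, take the cover $M\rtimes\Gamma_0$, where $\Gamma_0$ acts on $M$ through $G$.

We turn to part (B). If $L/K$ is unramified and $H\le G$, then $L_\emptyset$ is unramified over $L^H$ and contains the Hilbert $p$-class field of $L^H$. So $A_{L^H}$ is the $p$-part of the abelianisation of the preimage of $H$ in $\Gamma_L$. Given a $\Lb$-module $M$, choose an unramified $L/K$ with $\Gamma_L\cong M\rtimes\Gamma_0$. Then $A_{L^H}\cong A_{L_0^H}\oplus M_H$ for all $H$, and hence
$$\ord_ph_L(\Theta)=\ord_ph_{L_0}(\Theta)+\varphi(M).$$
Both assertions of (B) now follow from Lemmas~\ref{lem:divisible} and~\ref{lem:values}, since $\varphi(M^k)=k\varphi(M)$.

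In part (C)(i), suppose first that $U_L\cong M\oplus P$. As $p$ is odd, a $p$-singular element fixes no infinite place of $L$. By Herbrand's theorem it has trace $-1$ on $U_L$, and so also on $M$. Conversely, suppose that $M$ satisfies the trace condition, and for the moment allow $p$ to be any prime. Take $\Gamma$ as in Lemma~\ref{lem:syzygy}, and use Theorem~\ref{thm:realise} to find a standard $L/K$ with $\Gamma_L\cong\Gamma$ and $r=r(K)>b$. Proposition~\ref{prop:tate} gives an exact sequence
\begin{equation}\label{eq:final}
0\to\Lambda\to M\oplus P\oplus\Lambda^{r+a-b}\to E_L\to0.
\end{equation}
For odd $p$ it splits, so $U_L\cong M\oplus P\oplus\Lambda^{r+a-b-1}$. If $\Q_p\oplus(\Q_p\otimes M)$ is free, then the character of the projective complement of $M$ is a multiple of the regular character, so that complement is free.

For part (C)(ii), let $M$ be any lattice, let $k$ be larger than its $\Z_p$-rank, and let $M'$ be the kernel of a surjection from a free module onto $M^k$. The lattice $M^k\oplus M'\oplus I$ satisfies the trace condition. Applying \eqref{eq:final} to it, we find a standard $L/K$ such that $E_L$ is the quotient of $M^k\oplus N$, for some lattice $N$, by the submodule generated by a single element $(x_1,\dots,x_k,y)$. The $x_i$ are linearly dependent over $\Z_p$. After applying an element of $\GL_k(\Z_p)$, we may therefore assume that $x_1=0$. The first copy of $M$ is then a direct summand of $E_L$, and hence of $U_L$.
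\end{proof}

\end{document}
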